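\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Su}{\mathbf{S}}
\newcommand{\Foam}{\mathbf{SFoam}}
\newcommand{\Link}{\mathbf{SLink}}
\newcommand{\Web}{\mathbf{SWeb}_q}
\newcommand{\SC}{\mathbf{SC}}
\newcommand{\Kh}{\mathbf{Kh}}
\newcommand{\SKh}{\mathbf{SKh}}
\newcommand{\MKh}{\mathbf{SMKh}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
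\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Kar}{Kar}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Monoidal Khovanov homology and positivity of skein algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the Queffelec--Wedrich homology of links in a thickened surface to a monoidal functor. Its target is a derived category of $\mathfrak{gl}_2$ foams whose Grothendieck ring is the $\mathfrak{gl}_2$ skein algebra. The construction covers every oriented surface of finite type other than the sphere. On closed surfaces of genus at least two, we show that neither the homotopy category of foams nor its semisimple truncation can serve as such a target. We also prove that the bracelets basis of the quantum skein algebra of a closed surface has positive structure constants, which was the remaining case of the Fock--Goncharov--Thurston conjecture for these algebras.
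\end{abstract}
\maketitle

\section{Introduction}

Khovanov homology turns the Jones polynomial into a functor, and one would like the same for skein modules of $3$-manifolds. The skein module of a thickened surface is an algebra under superposition, so its categorification should be monoidal. Queffelec and Wedrich \cite{QW} categorified the underlying module. They conjectured that the multiplication can be categorified as well, and related this to a positivity conjecture of Fock--Goncharov and Thurston. In this article we categorify the multiplication and prove the positivity conjecture.

Throughout, $\Su$ is a connected oriented surface of finite type. We exclude the sphere, whose skein algebra is the ground ring. Our notation and the numbering of cited statements follow the June 2018 version of \cite{QW}.

\subsection{Skein algebra categorification}

Let $\Link$ be the category of oriented links in $\Su\times[0,1]$ and cobordisms up to isotopy. It is monoidal under superposition $\star$. Links are $1$-labeled unless we say otherwise. Let $\Foam$ be the $\Q$-linear category of $\mathfrak{gl}_2$ webs and foams on $\Su$, and $\Web$ the $\mathfrak{gl}_2$ skein algebra. The main theorem of \cite{QW} provides a functor
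\[\SKh\colon\Link\to\mathrm K(\Foam)\]
to the bounded homotopy category, and an isomorphism of modules $K_0(\Foam)\cong\Web$. Our first result strengthens it as follows.

\begin{theorem}\label{thm:main}
There is a pretriangulated $H_1(\Su)\times\Z$-graded dg category $\SC$ with a homotopy coherent monoidal structure, exact in each variable, and a monoidal functor
\[\MKh\colon\Link\to h\SC\]
to its homotopy category, with the following properties.
\begin{enumerate}
\item $\SC$ is generated by the webs on $\Su$. For webs $W,W'$ we have $\Ext^i(W,W')=0$ if $i>0$, and $\Ext^0(W,W')=\Foam(W,W')$. There is an exact functor $\pi\colon h\SC\to\mathrm K(\Foam)$ that fixes webs and foams, and $\pi\circ\MKh\cong\SKh$.
\item $\pi$ induces an isomorphism $K_0(\SC)\cong\Web$ of $H_1(\Su)$-graded $\Z[q^{\pm1}]$-algebras. It sends $[\MKh(L)]$ to the evaluation of $L$.
\item $\mathrm{Diff}^+(\Su)$ acts on $\SC$ by monoidal equivalences, and $\MKh$ is equivariant.
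\end{enumerate}
\end{theorem}

These are the properties requested in \cite[Conjecture 1.8]{QW}, with one difference. The conjecture asks for a monoidal functor that factors through $\SKh$, whereas ours lifts $\SKh$. We do not know whether such a factorization exists. The two targets considered in \cite{QW} for a general surface, however, both fail.

\begin{proposition}\label{prop:nogo}
Let $\Su$ be closed of genus at least two.
\begin{enumerate}
\item No monoidal structure on $\mathrm K(\Foam)$ makes $\SKh$ monoidal.
\item No monoidal structure on the semisimple category $\Kar(\Foam_0)_{\mathrm{dg}}$ makes the truncation of $\SKh$ monoidal on links with labels $1$ and $2$.
\end{enumerate}
\end{proposition}

Part (2) rules out the approach of \cite[Questions 1.9]{QW}. The categorified Frohman--Gelca formula \cite[Conjecture 1.15]{QW}, which concerns the torus, is not treated here.

Queffelec \cite{Q} proved that Khovanov homology is functorial under foams. This gives a superposition bifunctor on webs, but does not extend it to complexes. Hogancamp--Rose--Wedrich \cite{HRW} built derived Bar-Natan categories for surfaces with boundary, generalizing the derived trace of \cite{GHW}. They proposed these as the right setting for the multiplication and left its construction open. Allegretti--Kim--Shan \cite{AKS} categorified skein algebras in genus zero by convolution of coherent sheaves.

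We define $\SC$ as a homotopy colimit of the foam categories of disks in $\Su$. Over a disk, superposition is determined up to a contractible choice, which supplies all higher coherences. This use of rigidity goes back to Bar-Natan's simple tangles \cite{BN}, and it appears in coherent form in the braiding of Soergel bimodules in \cite{LMRSW}. The passage from disks to $\Su$ rests on a moving lemma, in the spirit of the small blob lemma of Morrison--Walker \cite{MW}.

\subsection{Positivity in skein algebras}

Let $\Sk_A(\Su)$ be the Kauffman bracket skein algebra. Let $T_n$ and $S_n$ be the Chebyshev polynomials, with $T_0=S_0=1$ and, for $n\geq1$,
\[T_n(u+u^{-1})=u^n+u^{-n},\qquad S_n(u+u^{-1})=u^n+u^{n-2}+\dots+u^{-n}.\]
A multi-curve $\mu$ consists of $n_j$ parallel copies of disjoint, pairwise non-isotopic, non-contractible simple closed curves $c_j$. The elements $T(\mu)=\prod_jT_{n_j}(c_j)$ form the \emph{bracelets basis}, and the elements $S(\mu)=\prod_jS_{n_j}(c_j)$ form the \emph{bands basis}.

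\begin{theorem}\label{thm:pos}
For every $\Su$, the structure constants of the bracelets basis of $\Sk_A(\Su)$ lie in $\N[A^{\pm1}]$.
\end{theorem}

This was conjectured by Thurston \cite[Conjecture 4.20]{Thu}, following Fock--Goncharov \cite{FoG}. By \cite[Proposition 2.15]{QW} it is equivalent to \cite[Conjecture 1.10]{QW}. It was known at $A=1$ \cite{Thu}, for the torus \cite{FG}, and for the four-holed sphere and the one-holed torus \cite{Bou}. Mandel--Qin \cite{MQ} then proved it for all surfaces with boundary, using cluster structures. The new cases are the closed surfaces of genus at least two, and they imply the cases with boundary.

The proof does not use Theorem~\ref{thm:main}. It derives Theorem~\ref{thm:pos} from the positivity of the bands basis, which Queffelec obtained by categorification. The hope for such an implication is expressed in \cite{Q}. We isolate a structure constant by multiplying with a highly twisted multi-curve. This imitates the expansion of theta functions near a given direction, for which Dehn twists are used in \cite{MQ}.

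\section{Foam categories on disks}

Let $\cV$ be the $\infty$-category of small $q$-graded dg categories over $\Q$, up to Morita equivalence. It is presentable, and its tensor product preserves colimits in each variable. We represent its objects by their categories of perfect complexes. For $\cN\in\cV$, the morphisms of $h\cN$ are the homotopy classes of closed maps of homological degree zero that are homogeneous in $q$. The functor $h$ is lax monoidal. Equivalences in $\cV$ and relations in $K_0$ always have $q$-degree zero.

Let $D$ be a disk and $b\subset\partial D$ a finite set of signed points that is \emph{balanced}, meaning that the signs sum to zero. We write $\cB(D,b)$ for the category of webs with $1$-labeled boundary $b$ and foams between them. Put $\cK(D,b)=\Perf\cB(D,b)$ and $R=\Q[x]/(x^2)$. Corners created by gluing are smoothed. We use three known facts.

\begin{enumerate}
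\item[(F1)] Erasing $2$-labeled edges gives an equivalence from $\cB(D,b)$ to Bar-Natan's category of dotted cobordisms, compatible with gluing up to signs \cite{BHPW}. So every web is a sum of shifts of \emph{reduced} webs, whose underlying curves are crossingless matchings. If the underlying curve of $W$ has $r$ circles and $s$ arcs, then
\[\End(W)\cong\End_\Q(R^{\otimes r})\otimes R^{\otimes s}.\]
Saddles are non-zero. Adding a small arc at the boundary tensors morphism complexes with $R$. Morphisms between oriented crossingless tangles are spanned by dotted disks, and hence by oriented cobordisms, since a handle equals twice a dot.
\item[(F2)] The Khovanov complex is a functor $\Kh$ from oriented tangles and cobordisms up to isotopy to $h\cK(D,b)$. It commutes with planar gluing, and it fixes crossingless tangles and planar cobordisms \cite{Bl,ETW,BHPW}.
\item[(F3)] Let $\cB$ be a linear category and $F,F'\colon\Perf\cB\to\cN$ functors in $\cV$. Suppose that $\Ext^i(FW,F'W')=0$ for all $i<0$ and $W,W'\in\cB$. Then the space of natural transformations $F\to F'$ is discrete, and it is the set of natural transformations between the induced functors $\cB\to h\cN$. This is read off from the Hochschild complex.
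\end{enumerate}

An oriented tangle diagram in a union of disks, with balanced input disks removed, defines a dg functor by gluing. We call the input disks \emph{holes}. Braids in an annulus define equivalences.

\begin{lemma}\label{lem:schur}
Let $g$ be a diagram with holes that has no crossings and no closed components. Then the space of automorphisms of its functor is the discrete group $\Q^\times$. The same holds after composing with equivalences.
\end{lemma}

\begin{proof}
By (F3), it suffices to consider a natural automorphism $\eta$ on tuples of reduced webs. Let $W$ be the result of gluing such a tuple into $g$. Every circle of its underlying curve passes through a hole, so $\eta$ commutes with the dot on that circle. By (F1), $\eta$ acts on $W$ by a polynomial in dots. This has degree zero and is therefore a scalar. Any two tuples are connected by a chain of saddles, which remain non-zero after gluing. Hence all these scalars agree.
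\end{proof}

Consider a hole $(D,b)$ with radial strands inside a larger disk, and a further strand $\ell$ that lies above everything or below everything. Letting $\ell$ pass to the left or to the right of $D$ gives functors $\Phi_L$ and $\Phi_R$ on $\cK(D,b)$. Each of them adds a small arc and then applies an annular braid. For a tangle $T$ in $D$, sweeping $\ell$ across $T$ induces an isomorphism
\[\rho_T\colon\Phi_L\Kh(T)\to\Phi_R\Kh(T).\]
By (F2), it is natural with respect to cobordisms.

\begin{lemma}\label{lem:sweep}
There is an equivalence $\theta_b\colon\Phi_L\to\Phi_R$ of functors in $\cV$ whose value on $\Kh(T)$ is $\rho_T$ for every tangle $T$.
\end{lemma}

\begin{proof}
Choose an annular braid $\gamma$ from an alternating boundary condition $b_0$ to $b$. The oriented matchings $E$ generate $\cB(D,b_0)$, and the morphisms between them are spanned by cobordisms. So the maps $\rho_{\gamma E}$ are natural in $E$. By (F1), the morphism complexes between the objects $\Phi_L\gamma E\simeq\Phi_R\gamma E$ have cohomology only in degree zero. Thus (F3) gives $\Phi_L\gamma\simeq\Phi_R\gamma$, and hence some equivalence $\theta_b$.

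Call $T$ \emph{good} if $\theta_b$ takes the value $\rho_T$ on it. This property is invariant under isotopy. Every balanced $b$ bounds an oriented matching $E$. The degree zero endomorphisms of $\Phi_LE$ are scalars, so we can rescale $\theta_b$ to make $E$ good. Any other oriented matching receives a non-zero cobordism from $E$, consisting of disks. As $\Phi_L$ is faithful, naturality shows that this matching is good too. Circles are removed by cobordisms, so all crossingless tangles are good.

Every tangle is built from the empty one by attaching collars $g$ that contain a cup, a cap, or a crossing of two adjacent oppositely oriented strands. Indeed, any crossing can be rotated into this form. Suppose that $g$ leads from $b$ to $b'$. Move $\ell$ across the collar by Reidemeister moves and across $D$ by $\theta_b$. This gives an equivalence $\Phi_Lg\simeq\Phi_Rg$ whose value on a good tangle $T$ is $\rho_{gT}$. By Lemma~\ref{lem:schur}, it is a scalar multiple of $\theta_{b'}g$.

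There is a crossingless $T$ such that $gT$ is isotopic to a crossingless tangle: if $g$ is a crossing, let $T$ join its two strands. So the scalar is $1$. Hence $g$ takes good tangles to good tangles, and all tangles are good.
\end{proof}

\section{The local superposition product}

\subsection{Patches}

A \emph{disk system} is a finite disjoint union of closed disks in $\Su$. A compact set is \emph{inessential} if it lies in the interior of a disk system. Adding finitely many points preserves this property.

The disk systems around an inessential set are cofiltered. Indeed, the components of the intersection of two open disks are simply connected, as one sees in the universal cover, which is a plane.

\begin{definition}
A \emph{patch} $x=(U_x,e_x)$ consists of a disk system $U_x$ and a compact oriented $1$-manifold $e_x$, properly embedded in $\Su\setminus\inte U_x$. We require that $\partial e_x$ is balanced on each disk, and that no closed component of $e_x$ is contractible in $\Su$.

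For $n\geq0$ we write $(x_1,\dots,x_n)\prec x$ if every $U_{x_i}$ lies in $\inte U_x$, every $e_{x_i}$ is transverse to $\partial U_x$, and $e_x$ is the disjoint union of the sets $e_{x_i}\setminus\inte U_x$.
\end{definition}

Let $\cI$ be the non-symmetric colored operad whose colors are the patches, and whose operations are these relations and the identities. Its unary operations form a poset $I$. We call a tuple $\bx=(x_1,\dots,x_n)$ \emph{mergeable} if it is the source of an operation. This holds exactly if
\[Z(\bx)=\bigcup_iU_{x_i}\ \cup\ \bigcup_{i\neq j}(e_{x_i}\cap e_{x_j})\]
is inessential. The targets of a mergeable tuple form a cofiltered poset. The mergeable tuples form a downward closed subset $I_n\subset I^n$.

We write $\cB(x)$ and $\cK(x)$ for the tensor products of the categories of the disks of $U_x$. Let $\cT(x)$ be the category of links and cobordisms that lie over $e_x$ outside $U_x$, modulo isotopies of the same kind. It is equivalent to a product of tangle categories, so we have a functor $\Kh\colon\cT(x)\to h\cK(x)$. Superposition makes $\cT$ an $\cI$-algebra in categories, with coherence isomorphisms given by rescaling heights. It maps to $\Link$ compatibly with superposition.

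\subsection{Superposition of complexes}

Let $(x_1,\dots,x_n)\prec x$. A \emph{position} is a tuple $f$ of diffeomorphisms $f_i$, supported in $\inte U_x$, with two properties:
\begin{itemize}
\item $f_i(U_{x_i})$ is disjoint from $f_j(U_{x_j}\cup e_{x_j})$ whenever $i\neq j$;
\item the curves $f_i(e_{x_i})$ are in general position.
\end{itemize}
Placing these curves in successive layers gives a diagram with holes in $U_x$, and so a functor
\[m_f\colon\cK(x_1)\otimes\dots\otimes\cK(x_n)\to\cK(x).\]
By Smale's theorem, each $f_i$ is joined to the identity by an isotopy in $U_x$, which is unique up to homotopy. Performing these isotopies in their layers gives, by (F2), an isomorphism
\[\alpha_f\colon\Kh(L_1\star\dots\star L_n)\cong m_f(\Kh L_1,\dots,\Kh L_n),\]
natural in $L_i\in\cT(x_i)$.

\begin{proposition}\label{prop:local}
The categories $\cK(x)$ form an $\cI$-algebra in $\cV$, and $\Kh\colon\cT\to h\cK$ is a map of $\cI$-algebras. Each operation is given by $(m_f,\alpha_f)$ for any position $f$. The restriction to $I$ is the diagram of gluing functors.
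\end{proposition}

\begin{proof}
Consider the $\infty$-operad over $\cI$ whose operations over $(x_1,\dots,x_n)\to x$ are all pairs $(m,\alpha)$. Here $m\colon\bigotimes_i\cK(x_i)\to\cK(x)$ is a functor in $\cV$, and $\alpha$ is a natural isomorphism of the above form. Formally, this operad comes from the comma category of the lax monoidal functor $h$, by pulling back along $\cT$. A section of it is exactly the structure that we want.

First, the pairs $(m_f,\alpha_f)$ over a fixed operation lie in one path component. After shrinking the holes, a generic path between two positions consists of planar isotopies, Reidemeister moves away from the holes, and passages of a strand over or under a hole. The first two kinds induce equivalences of functors directly, and the third does so by Lemma~\ref{lem:sweep}. On tangles, all three act by the map of the isotopy. So they are compatible with the $\alpha_f$.

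Second, this component is contractible. Choose a position that shrinks the layers into disjoint disks lying side by side, so that all crossings are in a collar of $\partial U_x$. Then $m_f$ is a crossingless diagram followed by annular braids. The diagram has no closed components, by the definition of a patch. By Lemma~\ref{lem:schur}, the automorphism space of $m_f$ is $\Q^\times$. Only the scalar $1$ preserves $\alpha_f$.

Finally, positions compose, and the associated pairs compose accordingly. So these components, together with those of the identities, form a suboperad. It maps to $\cI$ by an equivalence, which gives the section. The gluing functors define a section of this suboperad over $I$, so they agree with the restriction.
\end{proof}

\section{Derived foam categories on surfaces}

For a subposet $P\subset I$ we put $\cK_P=\colim_{x\in P}\cK(x)$ in $\cV$. We write $\cM=\cK_I$.

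\subsection{Moving patches}

Call $J\subset I$ \emph{ample} if it is downward closed and has the following property. For every $x\in J$ and $p\in\Su$ there is $x'\succ x$ with $p\in\inte U_{x'}$, such that $\phi x'\in J$ for all diffeomorphisms $\phi$ that are $C^1$-close to the identity. By cofilteredness, finite intersections of ample sets are ample.

Fix a complete metric on $\Su$ with positive injectivity radius. The \emph{size} $|Z|$ of a compact set is the infimum of the sums of radii of its finite covers by balls. Two intersecting balls lie in a ball whose radius is the sum of theirs. So, for $\epsilon$ below the injectivity radius, a set of size less than $\epsilon$ lies in the interior of a disk system of size less than $\epsilon$. In particular,
\[I_\epsilon=\{x\in I: |U_x|<\epsilon\}\]
is ample.

We will use the usual fragmentation lemma. Given a finite open cover of a compact set, a diffeomorphism supported in that set and $C^1$-close to the identity is a product of such diffeomorphisms, one supported in each member of the cover.

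\begin{lemma}\label{lem:slide}
Let $J\subset I$ be downward closed, let $P\subset J$, and let $\phi$ be supported in the interior of a disk $V$. Suppose that every $y\in P$ admits $z\in J$ with $y\prec z$ and $V\subset\inte U_z$. Then the two functors $\cK_P\to\cK_J$ induced by the inclusion and by $\phi$ are isomorphic.
\end{lemma}

\begin{proof}
Let $Q$ be the poset of such pairs $(y,z)$. The projection $Q\to P$ is a cartesian fibration with cofiltered fibers, so it is cofinal. Over $Q$, the two cocones factor through $\cK(y)\to\cK(z)$ and through $\cK(y)\cong\cK(\phi y)\to\cK(z)$. The trace of an isotopy in $V$ from the identity to $\phi$ is an isomorphism between these functors, strictly natural in $(y,z)$.
\end{proof}

\begin{lemma}\label{lem:small}
If $J$ is ample, then $\cK_{J\cap I_\epsilon}\to\cK_J$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\cK_\delta(x)$ be the colimit of $\cK$ over $\{y\in I_\delta:y\leq x\}$. Given $x'\prec x''$ and $\delta\leq\epsilon$, we claim that for small $\delta'$ the square
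\begin{equation}\label{eq:square}
\begin{array}{ccc}
\cK_{\delta'}(x')&\longrightarrow&\cK_\delta(x'')\\
\downarrow&&\downarrow\\
\cK(x')&\longrightarrow&\cK(x'')
\end{array}
\end{equation}
has a diagonal filler $\cK(x')\to\cK_\delta(x'')$.

Choose an isotopy in $\inte U_{x''}$ that shrinks $U_{x'}$ to size less than $\delta$, and let $\phi$ be its endpoint. Fragment it into diffeomorphisms supported in disks of size less than $\delta/2$ in $\inte U_{x''}$. Let $C\geq1$ be a Lipschitz constant for all partial products, and put $\delta'=\delta/4C$. Then Lemma~\ref{lem:slide} applies at every step. So the top map of \eqref{eq:square} is isomorphic to the map induced by $\phi$, which factors as
\[\cK_{\delta'}(x')\to\cK(x')\cong\cK(\phi x')\to\cK_\delta(x'').\]
In $\cK(x'')$, this isomorphism becomes the trace of an isotopy, which is defined on all of $\cK(x')$. This proves the claim.

Fix $\cN\in\cV$. For $x\in J$, the pairs $(x',\delta)$ with $x\prec x'\in J$ and $\delta\leq\epsilon$ are cofiltered. Define a presheaf on $J$ by
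\[G(x)=\colim_{(x',\delta)}\Map(\cK_\delta(x'),\cN).\]
By the claim, $G(x)\simeq\colim_{x'}\Map(\cK(x'),\cN)$. The patches $x'$ obtained from $x$ by adding a thin collar are coinitial, and they satisfy $\cK(x)\simeq\cK(x')$. Hence $G(x)\simeq\Map(\cK(x),\cN)$, naturally in $x$. Now consider the restriction maps
\[\Map(\cK_J,\cN)\to\Map(\cK_{J\cap I_\epsilon},\cN)\to\lim_JG\to\lim_{J\cap I_\epsilon}G.\]
Both composites of two consecutive maps are equivalences, so all three maps are.
\end{proof}

Let $\Gamma$ be a finite family of compact $1$-manifolds in $\Su$. Let $I^\Gamma$ consist of the patches $x$ such that $e_x$ is transverse to each member of $\Gamma$. This set is upward closed, and membership is a $C^1$-open condition.

\begin{lemma}\label{lem:generic}
If $J$ is ample, then $\cK_{J\cap I^\Gamma}\to\cK_J$ is an equivalence.
\end{lemma}

\begin{proof}
Let $P\subset J$ be finite. Cover a compact neighborhood of its patches by the interiors of finitely many disks. By ampleness, we can choose them so that each disk satisfies the hypothesis of Lemma~\ref{lem:slide} for all small perturbations of $P$.

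By transversality there is $\phi$, arbitrarily close to the identity, with $\phi P\subset J\cap I^\Gamma$. It induces a functor $s\colon\cK_P\to\cK_{J\cap I^\Gamma}$. Fragmenting $\phi$ and applying Lemma~\ref{lem:slide}, we see that $s$ becomes isomorphic to the canonical functor in $\cK_J$. All partial products keep $P\cap I^\Gamma$ inside $I^\Gamma$, which is upward closed. So over $P\cap I^\Gamma$ this isomorphism already exists in $\cK_{J\cap I^\Gamma}$.

The functor in the statement is the filtered colimit of the functors $\cK_{P\cap I^\Gamma}\to\cK_P$. Every object, morphism and homotopy in a filtered colimit comes from some stage. The functors $s$ therefore show that it is essentially surjective, and bijective on the cohomology of morphism complexes.
\end{proof}

\subsection{The superposition product}

For a functor $p\colon E\to B$ of small categories and a diagram $H$ on $E$, we have
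\begin{equation}\label{eq:lifts}
\colim_EH\simeq\colim_\sigma\ \colim_{\tau\in E_\sigma}H(\tau_0).
\end{equation}
Here $\sigma$ runs over the simplices of the nerve of $B$, the category $E_\sigma$ consists of the lifts of $\sigma$, and $\tau_0$ is the first vertex. Indeed, both sides realize the bisimplicial object indexed by commutative grids in $E$ whose columns lie over identities.

\begin{proposition}\label{prop:fubini}
The functor $\colim_{\bx\in I_n}\bigotimes_i\cK(x_i)\to\cM^{\otimes n}$ is an equivalence.
\end{proposition}

\begin{proof}
For $\bx\in I_{n-1}$, the set $J(\bx)=\{y:(\bx,y)\in I_n\}$ is ample, because being inessential is an open condition. Let $\Gamma$ consist of the $e_{x_i}$, and choose a disk system $V$ around $Z(\bx)$. If $\epsilon$ is small, any family of balls of total radius less than $\epsilon$ misses some parallel copy of $\partial V$ in a fixed collar. Hence $I_\epsilon\cap I^\Gamma\subset J(\bx)$. By Lemmas~\ref{lem:small} and~\ref{lem:generic}, the colimit over $I_\epsilon\cap I^\Gamma$ computes both $\cK_{J(\bx)}$ and $\cM$. Thus $\cK_{J(\bx)}\simeq\cM$.

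Now apply \eqref{eq:lifts} to $I_n\to I_{n-1}$. The lifts of $\bx^0\leq\dots\leq\bx^k$ are the chains $y_0\leq\dots\leq y_k$ in $J(\bx^k)$. Evaluation at $y_0$ is a right adjoint, and so it is cofinal. The inner colimit is therefore $\bigotimes_i\cK(x^0_i)\otimes\cM$. The projection $I_{n-1}\times I\to I_{n-1}$ has the same inner colimits. The proposition follows by induction on $n$.
\end{proof}

Let $\cE$ be the monoidal envelope of $\cI$. Its objects are the finite sequences of patches. A morphism is a monotone map of index sets, together with an operation of $\cI$ for each fiber. The colimit
\[\cK_\cE=\colim_{\bx\in\cE}\ \bigotimes_i\cK(x_i)\]
is an associative algebra in $\cV$. It is the universal one that receives a map from the $\cI$-algebra $\cK$; see \cite[Sections 2.2.4 and 3.1.3]{Lu}.

\begin{proposition}\label{prop:monoidal}
The functor $\cM\to\cK_\cE$ is an equivalence. So $\cM$ is monoidal, and on mergeable patches its product is given by the functors $m_f$.
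\end{proposition}

\begin{proof}
Let $\cE'\subset\cE$ be the full subcategory of mergeable sequences. The targets of such a sequence are cofiltered, so $I\to\cE'$ is cofinal. To compare $\cE'$ with $\cE$, apply \eqref{eq:lifts} to their projections to the category of finite ordinals.

Let $\sigma=(n_0\to\dots\to n_k)$, and let $r_j$ be the cardinalities of the fibers of $n_0\to n_k$. Taking the first vertex gives cartesian fibrations
\[\cE_\sigma\to\prod_jI_{r_j},\qquad\cE'_\sigma\to I_{n_0}.\]
Their fibers are non-empty, since a merger factors through any intermediate grouping by slightly shrinking its disks. The fibers are cofiltered, since common lower bounds can be chosen successively at the vertices $1,\dots,k$. So both functors are cofinal. By Proposition~\ref{prop:fubini}, both inner colimits map by equivalences to $\cM^{\otimes n_0}$.
\end{proof}

The proofs in this section have used three properties of $\cK$: diffeomorphisms act on it, isotopies in disks have traces, and adding collars gives equivalences. They apply word for word to $\cT$ in the $(2,1)$-category of categories. Hence $\colim_I\cT$ is the universal monoidal category that receives a map from $\cT$, and we obtain monoidal functors
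\begin{equation}\label{eq:span}
\Link\longleftarrow\colim_I\cT\longrightarrow h\cM.
\end{equation}

\subsection{Decategorification}

\begin{lemma}\label{lem:present}
The functors $\colim_I\cT\to\Link$ and $\Kar(\colim_I\cB)\to\Kar(\Foam)$ are equivalences. The colimits are taken in categories and in additive linear categories, respectively.
\end{lemma}

\begin{proof}
Let $\hat I\supset I$ be the poset of pairs $(U,w)$, where $w$ is any web outside the disk system $U$. We first treat $\colim_I\cT$ and $\colim_{\hat I}\cB$. These are generated by the morphisms supported in disk systems, subject to the relations that hold in a disk system. Crossings and contractible circles can always be added to the disk system, and by cofilteredness the way of doing so does not matter.

The categories $\Link$ and $\Foam$ have presentations by movies; compare \cite[Lemma 4.2]{QW}. The generators are the ambient isotopies of $\Su$ and the elementary moves near a point. The relations are of four kinds:
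\begin{itemize}
\item movie moves and foam relations in small disks;
\item commutation of elementary moves with distant ones and with ambient isotopies;
\item triviality of the ambient isotopies that preserve the diagram;
\item homotopies of ambient isotopies.
\end{itemize}
A $k$-parameter family of diffeomorphisms can be deformed and subdivided into cells that are each supported in $k$ small disks \cite[Appendix B]{MW}. For $k=1$, this expresses ambient isotopies through local ones. For $k=2$, it shows that the expression depends only on the homotopy class. After fragmentation, the other relations involve at most two small disks, so they hold in a disk system. Thus $\colim_I\cT\simeq\Link$ and $\colim_{\hat I}\cB\simeq\Foam$.

It remains to pass from $\hat I$ to $I$. Given $(U,w)$, insert at least three digons into every $2$-labeled edge or circle of $w$. Then $U$, the remaining $2$-labeled edges, and any two of the digons together form an inessential set. So gluing defines a functor from $\cB(U,w)$ to $\colim_I\cB$. Each digon carries an idempotent that projects onto a shifted $2$-labeled edge. These idempotents act naturally on the functor and commute pairwise, since each such relation takes place in a patch. Take their joint image and undo the shift.

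Closing digons one at a time identifies the results for different choices of digons. For the same reason as before, the order does not matter. These identifications are compatible with enlarging $U$. We obtain a functor $\Foam\to\Kar(\colim_I\cB)$. It is inverse to the given one, because no digons are needed over $I$, and all digons can be closed in $\Foam$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cM_0$ be the homotopy colimit of the $\cB(x)$ in dg categories, so that $\cM=\Perf\cM_0$. The dg categories with cohomology in non-positive degrees are closed under colimits, and $H^0$ preserves these colimits. By Lemma~\ref{lem:present}, the summands of sums of objects of $\cM_0$ therefore form a copy of $\Kar(\Foam)$ in $h\cM$, without positive extensions. Let $\SC\subset\cM$ be the pretriangulated hull of the webs.

Gluing defines a functor $\cM\to\Perf\Foam$, which restricts to $\pi$. We define $\MKh$ by \eqref{eq:span} and Lemma~\ref{lem:present}. It sends a link to its cube of resolutions in some $\cK(x)$. So it takes values in $\SC$, and $\pi\circ\MKh\cong\SKh$. This proves (1).

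The map $K_0(\Foam)\to K_0(\SC)$ is surjective, and $\pi$ gives a left inverse. So $K_0(\SC)\cong\Web$ as modules, by \cite[Theorem 1.1]{QW}. Every patch has a homology class, obtained by filling in its disks. It is additive under the operations of $\cI$, and this gives the $H_1(\Su)$-grading.

Let $W$ and $W'$ be webs without $2$-labeled circles. They come from patches. After an isotopy, these patches are mergeable and the identity is a position. Then $W\otimes W'$ is the cube of resolutions of $W\star W'$, whose class is the skein product $W*W'$.

An arbitrary web acquires this form after digons are inserted, which multiplies its class by a power of $q+q^{-1}$. This element is not a zero divisor on $K_0(\cM)$. Indeed, $K_0(\cM)=K_0(\Kar\Foam)$ by \cite{Bon}, because there are no positive extensions. By the non-negativity of the grading \cite[Corollary 3.18]{QW}, this group is the direct sum of the $q$-shifts of one subgroup. Hence $[W\otimes W']$ is the class of $W*W'$ for all webs.

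Every object of $\cM$ is a summand of an object of $\SC$. By Thomason's theorem \cite{Tho}, $K_0(\SC)$ then embeds in $K_0(\cM)$, and an object lies in $\SC$ exactly if its class lies in $K_0(\SC)$. So $\SC$ is closed under the product, and (2) holds.

Finally, $\mathrm{Diff}^+(\Su)$ acts on $\cI$, $\cT$, $\cK$ and the positions. The construction involves no other choices, since the metric was used only to check that certain functors are equivalences. This proves (3).
\end{proof}

\section{Obstructions for the underived targets}

The first argument uses the monodromy of a dot around a closed curve, a phenomenon familiar from the derived trace \cite{GHW}.

\begin{proof}[Proof of Proposition~\ref{prop:nogo}(1)]
Choose a four-holed sphere in $\Su$ with non-contractible boundary curves, and oriented curves $c$ and $\mu$ in it with geometric intersection number two. Let $D$ be a small disk, away from $\mu$, that meets $c$ in an arc $a$. Let $L$ be $c$ with a trefoil tied in $D$, and let $F\colon L\to L$ be the isotopy that carries $D$ once along $c$. It suffices to show that $\SKh(F)=\id$ and $\SKh(F\star\id_\mu)\neq\id$.

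The isotopy $F$ is planar, so it acts on resolutions by its trace. This trace is natural in the web in $D$. It is the identity on $a$, which generates $\cB(D,\partial a)$. Hence $\SKh(F)=\id$.

The isotopy $F\star\id_\mu$ consists of planar isotopies and two sweeps. By Lemma~\ref{lem:sweep}, it acts through an automorphism of the gluing functor on $\cK(D,\partial a)$. On $a$, this automorphism is the identity of $X=\SKh(c\star\mu)$. The complex of the knotted arc is well known to be the sum of a shift of $a$ and a shift of the cone of the dot on $a$. On this cone the automorphism is $\id+\xi$, where $\xi$ maps the first copy of $X$ to the second. It is the sum of the two homotopies that move the dot through the crossings. For degree reasons, each of them is a non-zero multiple of the saddle opposite to the differential at its crossing.

The underlying curves of the four resolutions of $c\star\mu$ have no contractible components. Those of the two extreme resolutions are non-isotopic simple closed curves. A null-homotopy of $\xi$ would consist of foams of negative degree, and a foam of degree zero between the extreme resolutions. All of these vanish by \cite[Lemma 3.17 and Corollary 3.18]{QW}. On the other hand, the components of $\xi$ are pairs of pants. They are non-zero, because the twisted Blanchet TQFT of \cite[Section 5.2]{QW}, which exists by \cite{Q}, sends them to non-zero maps. So $\xi$ is not null-homotopic.
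\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nogo}(2)]
Let $u$ and $v$ be curves that meet once, let $z$ and $z'$ be the two smoothings of their crossing, and let $w$ be the boundary of a neighborhood of $u\cup v$. The curve $w$ is non-contractible. Resolving the two crossings of $z$ and $z'$ gives
\[zz'=A^{\pm2}u^2+A^{\mp2}v^2+w-A^2-A^{-2}=A^{\pm2}S_2(u)+A^{\mp2}S_2(v)+w.\]
Since $w^2=S_2(w)+1$, the empty multi-curve has coefficient $1$ in the bands expansion of $wzz'$.

Orient the curves. Let $X$ be $w\star z$, superposed with a $2$-labeled multi-curve that makes $X\star z'$ null-homologous. The image of $X$ in $\Kar(\Foam_0)_{\mathrm{dg}}$ is a shifted simple object with lamination $w\sqcup z$. By the computation above and \cite[Lemmas 2.13 and 2.14]{QW}, the image of $X\star z'$ has a shift of the unit as a summand.

In $\Link$, the curve $z'$ is dual to its reverse $\bar z'$. If the functor were monoidal, adjunction would give a non-zero homogeneous morphism from the image of $X$ to that of $\bar z'$. These are simple objects with different laminations, which is a contradiction.
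\end{proof}

\section{Positivity of the bracelets basis}

The skein algebra of the plane is the ground ring, and the torus is covered by \cite{FG}. Every other non-closed surface embeds in a closed surface of genus at least two, by attaching a one-holed torus at each end. Distinct multi-curves stay distinct under this embedding. So we assume from now on that $\Su$ is closed of genus at least two.

We call the elements of $\N[A^{\pm1}]$, including zero, \emph{positive}. We use the main result of \cite{Q}.

\begin{theorem}[Queffelec]\label{thm:bands}
If $\Su$ is not the torus, the bands basis of $\Sk_A(\Su)$ has positive structure constants.
\end{theorem}

The versions of this statement for $\Web$ and for $\Sk_A(\Su)$ are equivalent, by the proof of \cite[Proposition 2.15]{QW}.

\subsection{Chebyshev operators}

We write $i(-,-)$ for the geometric intersection number. Let $c$ be a simple closed curve and $\mu$ a multi-curve with $k=i(c,\mu)>0$. Let $t_c\mu$ be the result of giving all crossings of $c\star\mu$ the $A$-smoothing. Equivalently, cut $\mu$ along $c$ and reglue it with a shift by one strand. This \emph{fractional twist} permutes the multi-curves that meet $c$ in $k$ points. Its inverse is given by the opposite smoothing, and $t_c^k$ is the Dehn twist.

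\begin{lemma}\label{lem:leading}
Let $n\geq1$.
\begin{enumerate}
\item If $S(\nu)$ occurs in $T_n(c)S(\mu)$, then $i(d,\nu)\leq i(d,\mu)+n\,i(d,c)$ for every simple closed curve $d$.
\item If $k=i(c,\mu)>0$, then
\[T_n(c)S(\mu)\equiv A^{nk}S(t_c^n\mu)+A^{-nk}S(t_c^{-n}\mu)\]
modulo the span of the $S(\nu)$ with $i(c,\nu)<k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $\nu$ that occurs arises from $\mu$ and $n$ copies of $c$ by smoothing crossings and deleting components. This gives (1).

The span in (2) is also the span of the multi-curves $\nu$ with $i(c,\nu)<k$, and multiplication by $c$ preserves it. Write $\mu=\mu_0\sqcup\mu_1$, where $\mu_0$ consists of the components disjoint from $c$. Then $S(\mu)\equiv S(\mu_0)\mu_1$. A state of $c\star\mu_1$ that uses both smoothings has a turnback near $c$, and so meets $c$ fewer than $k$ times. Therefore
\[c\,S(\mu)\equiv S(\mu_0)\bigl(A^kt_c\mu_1+A^{-k}t_c^{-1}\mu_1\bigr).\]
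All components of $t_c^{\pm1}\mu_1$ meet $c$, so this is (2) for $n=1$. The general case follows from $T_n(u+u^{-1})=u^n+u^{-n}$.
\end{proof}

\begin{lemma}\label{lem:cheb}
If $i(c,\nu)>0$, then the coefficient of $S(\nu)$ in $T_n(c)S(\mu)$ is positive, for all $\mu$ and $n$.
\end{lemma}

\begin{proof}
Consider the quotient of $\Sk_A(\Su)$ by the span of the $S(\mu)$ with $i(c,\mu)=0$. Left multiplication by $c$ induces an operator $C$ on it. By Lemma~\ref{lem:leading} and Theorem~\ref{thm:bands},
\[C=X+X^{-1}+N,\qquad X\,S(\mu)=A^{i(c,\mu)}S(t_c\mu),\]
where $X$, $X^{-1}$ and $N$ have positive matrices in the bands basis. Let $z$ be a formal variable, and put $G=(1-zX)^{-1}(1-zX^{-1})^{-1}$. Then $1-zC+z^2=G^{-1}-zN$, and so
\[\sum_{n\geq0}T_n(C)z^n=(1-z^2)(1-zC+z^2)^{-1}=(1-z^2)\,G\sum_{j\geq0}(zNG)^j.\]
The series $G$ has positive coefficients, and so does
\[(1-z^2)G=1+\sum_{n\geq1}(X^n+X^{-n})z^n.\qedhere\]
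\end{proof}

\begin{lemma}\label{lem:far}
Let $P=T_{n_1}(c_1)\cdots T_{n_r}(c_r)$, where the $c_j$ are arbitrary non-contractible simple closed curves. There is a constant $K$ with the following property. If $i(c_j,\nu)>K$ for all $j$, then the coefficient of $S(\nu)$ in $P\,S(\lambda)$ is positive for every $\lambda$.
\end{lemma}

\begin{proof}
Take $K=\sum_{j,l}n_l\,i(c_j,c_l)$. The coefficient is a sum over chains $\nu=\nu_0,\nu_1,\dots,\nu_r=\lambda$. Each summand is the product of the coefficients of $S(\nu_{j-1})$ in $T_{n_j}(c_j)S(\nu_j)$. For a non-zero summand, Lemma~\ref{lem:leading}(1) gives $i(c_j,\nu_{j-1})\geq i(c_j,\nu)-K>0$. So every factor is positive by Lemma~\ref{lem:cheb}.
\end{proof}

\subsection{Extracting a structure constant}

We need two standard facts about disjoint, pairwise non-isotopic curves $g_j$.

First, let $M$ be a product of powers of the Dehn twists along the $g_j$, with exponents $e_j$ of the same sign. Then for all simple closed curves $b$ and $d$,
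\begin{equation}\label{eq:twist}
\Bigl|\,i(Mb,d)-\sum_j|e_j|\,i(g_j,b)\,i(g_j,d)\Bigr|\leq i(b,d);
\end{equation}
see \cite[Proposition 3.4]{FM}.

Second, suppose that $\lambda$ meets every $g_j$. Then the multi-curves $\prod_jt_{g_j}^{m_j}\lambda$ with $m_j\in\Z$ are pairwise distinct. Indeed, in Dehn--Thurston coordinates \cite{PH} for a pants decomposition that contains the $g_j$, the map $t_{g_j}$ changes the twist coordinate at $g_j$ by one and fixes all other coordinates.

\begin{lemma}\label{lem:extract}
Let $\mathcal G$ be a finite set of multi-curves and $\gamma\in\mathcal G$. Let $c_1,\dots,c_r$ be non-contractible simple closed curves, and let $K\in\N$. Then there are multi-curves $\lambda$ and $\nu$ such that
\begin{enumerate}
\item $i(c_j,\nu)>K$ for all $j$;
\item for $\gamma'\in\mathcal G$, the coefficient of $S(\nu)$ in $T(\gamma')S(\lambda)$ is a power of $A$ if $\gamma'=\gamma$, and is zero otherwise.
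\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the finite set consisting of the $c_j$ and the components of the members of $\mathcal G$. Choose a simple closed curve that meets every $d\in\mathcal D$, for example the image of any curve under a high power of a pseudo-Anosov map. Let $\lambda_0$ consist of $K+1$ copies of it. Suppose that $\gamma$ has $n_j$ copies of the curve $g_j$, and put
\[\lambda_s=\Bigl(\prod_jt_{g_j}^{n_j}\Bigr)^s\lambda_0.\]

For $d\in\mathcal D$, the integers $i(d,\lambda_s)-s\,i(d,\gamma)$ are non-increasing in $s$, by Lemma~\ref{lem:leading}. If $s$ is divisible by all $i(g_j,\lambda_0)$, then $\lambda_s$ is obtained from $\lambda_0$ by Dehn twists, and \eqref{eq:twist} bounds these integers from below. So they are eventually constant. If $i(d,\gamma)=0$, they are constant from the start, since the same inequality holds for the inverse twists. For large $s$, the multi-curves $\lambda=\lambda_s$ and $\nu=\lambda_{s+1}$ therefore satisfy
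\begin{equation}\label{eq:growth}
i(d,\lambda)>K,\qquad i(d,\nu)=i(d,\lambda)+i(d,\gamma)\qquad\text{for all }d\in\mathcal D.
\end{equation}
This gives (1).

Suppose that $S(\nu)$ occurs in $T(\gamma')S(\lambda)$, where $\gamma'$ has $m_l$ copies of the curve $d_l$. Lemma~\ref{lem:leading}(1) gives $i(d_l,\nu)\leq i(d_l,\lambda)$. By \eqref{eq:growth}, it follows that $i(d_l,\gamma)=0$ and $i(d_l,\nu)=i(d_l,\lambda)$ for all $l$.

Now apply the factors $T_{m_l}(d_l)$ to $S(\lambda)$ one at a time. None of them increases the intersection number with any component of $\gamma'$. So at each step only the two terms of Lemma~\ref{lem:leading}(2) can contribute to $S(\nu)$. Hence
\[\prod_jt_{g_j}^{n_j}\lambda=\nu=\prod_lt_{d_l}^{\pm m_l}\lambda\]
for some choice of signs. The curves $g_j$ and $d_l$ are mutually disjoint, and all of them meet $\lambda$. By the second fact above, $\gamma'=\gamma$ and all signs are positive. In that case the coefficient is $A^{i(\gamma,\lambda)}$.
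\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Write $T(\alpha)T(\beta)=\sum_{\gamma\in\mathcal G}C_\gamma T(\gamma)$ with $\mathcal G$ finite. Let $K$ be the constant of Lemma~\ref{lem:far} for $P=T(\alpha)T(\beta)$. Given $\gamma\in\mathcal G$, choose $\lambda$ and $\nu$ as in Lemma~\ref{lem:extract}, where the $c_j$ are the components of $\alpha$ and $\beta$. The coefficient of $S(\nu)$ in $P\,S(\lambda)$ is then $C_\gamma$ times a power of $A$. It is positive by Lemma~\ref{lem:far}. Hence $C_\gamma\in\N[A^{\pm1}]$.
\end{proof}

\end{document}
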